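# Complexity thresholds for slope-constrained drawing of complete graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given $n$ slopes and an integer $k$, can the complete graph on $k$ vertices be drawn with these slopes only? Pilatte proved that this problem is NP-complete, even for $n\le 2k^2$. We show that, for rational slopes, it is NP-complete for $n\le 3k+k^{\varepsilon}$ and polynomial for $n\le(3-\varepsilon)k$. For real slopes, the corresponding constant is $2$. The main ingredient is a structure theorem: if $k$ points, with boundedly many on any line, determine $O(k)$ slopes, then all but $O(1)$ of them lie on a conic. This proves a conjecture of Elekes. We also disprove the conjecture of Jamison on which the earlier algorithms relied, and show that its conclusion holds for large $k$ in the sharp range $n<\frac32(k-1)$.

## 1 Introduction

In a straight-line drawing of a graph, the vertices are distinct points of the plane and each edge is a segment that avoids the other vertices. A drawing of a complete graph is therefore a *simple* set, that is, a set with no three collinear points. We write $\operatorname{slp}(K)$ for the set of slopes determined by a point set $K$. A simple set of $k\ge3$ points has at least $k$ slopes, and equality holds exactly for the *affinely-regular* $k$-gons, the affine images of the regular one [9].

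**Definition 1.1.** The *slope-constrained complete graph drawing problem* (SCGD) is the following.

- **Input.** A set $S$ of $n$ slopes and an integer $k$.
- **Output.** YES if there is a simple set $K$ of $k$ points with $\operatorname{slp}(K)\subseteq S$, and NO otherwise.

Wade and Chu [22] solved the case $n=k$ in polynomial time. Pilatte [15] proved that SCGD is NP-complete for integer slopes, even when $n\le2k^2$. He gave a linear algorithm for $n\le k+1$, and a polynomial one for $n\le 2k-c_1$ that depends on the first conjecture below. He left the intermediate range open. We quote both conjectures as they are stated in [14, 15].

**Conjecture (Jamison [9]).** There is a constant $c_1$ such that every simple set of $k$ points with exactly $n\le 2k-c_1$ slopes is contained in an affinely-regular $n$-gon.

**Conjecture (Elekes [4]).** For all $m\ge 6$ and $C>0$, every sufficiently large set of $k$ points with at most $Ck$ slopes has $m$ points on a possibly degenerate conic.

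The first conjecture was proved for $n=k$ in [9] and for $n=k+1$ in [14]. Conclusions of the second kind were obtained for points on a curve of bounded degree [6, 16], and by Solymosi [19] for points in convex position. To our knowledge, the general case was open even for $m=6$.

Our main result locates the constant at which the complexity of SCGD changes.

**Theorem 1.2.** *Let $\varepsilon>0$ be fixed.*

*(a) SCGD restricted to $n\le 3k+k^\varepsilon$ is NP-complete for integer slopes.*

*(b) SCGD restricted to $n\le(3-\varepsilon)k$ is in P for rational slopes.*

Irrational slopes allow large regular polygons, and this lowers the constant.

**Theorem 1.3.** *Let $\varepsilon>0$ be fixed.*

*(a) SCGD restricted to $n\le 2k+k^\varepsilon$ is NP-hard for slopes given in the form $\tan(\pi u)$ with $u\in\mathbb Q$.*

*(b) SCGD restricted to $n\le(2-\varepsilon)k$ can be solved in polynomial time on a real RAM, for arbitrary real slopes.*

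Both theorems rest on the following one. It implies Elekes's conjecture, since a line is contained in a degenerate conic.

**Theorem 1.4.** *For all $C>0$ and $m\ge2$ there is a constant $C'$ with the following property. If $K$ is a set of $k$ points, with at most $m$ on any line, and $|\operatorname{slp}(K)|\le Ck$, then all but at most $C'$ points of $K$ lie on a non-degenerate conic.*

Jamison's conjecture, on the other hand, is false. The next theorem replaces it.

**Theorem 1.5.** *Let $K$ be a simple set of $k$ points with exactly $n$ slopes.*

*(a) Suppose that $n\le(2-\varepsilon)k$ and that $k$ is large in terms of $\varepsilon$. Then there is a union $U$ of at most $4/\varepsilon$ affinely-regular polygons of equal size, inscribed in one ellipse, such that $\operatorname{slp}(U)\subseteq\operatorname{slp}(K)$ and every point of $K$ other than the centre of the ellipse lies in $U$.*

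*(b) If $n<\frac32(k-1)$ and $k$ is large, then $K$ is contained in an affinely-regular $n$-gon.*

*(c) For infinitely many $k$, there is such a set with $n=\frac32(k-1)$ that is not in convex position.*

The paper is organized as follows.

- **Section 3** proves the two hardness results, assuming Theorem 1.4.
- **Section 4** proves Theorem 1.4.
- **Section 5** gives the algorithms and proves Theorem 1.5.

We do not settle the boundary cases $n\le3k$ (rational slopes) and $n\le2k$ (real slopes).

## 2 Notations and terminology

As in [15], $\mathbb H$ is the group of maps $x\mapsto\lambda x+t$ with $\lambda\in\mathbb R^*$ and $t\in\mathbb R^2$. We call $\lambda$ the *ratio* of the map. Two sets or lists of points are *homothetic* if an element of $\mathbb H$ maps one to the other. A *chord* of $K$ is a pair of distinct points of $K$. In an abelian group, we write $A\hat+A=\{a+b: a,b\in A,\ a\neq b\}$.

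From now on, *conic* means ellipse, parabola or hyperbola. A simple set of five points lies on exactly one conic.

Choose an origin $O$ on a conic $\mathcal Q$. Put $\psi(P)=\operatorname{slp}(OP)$ for $P\in\mathcal Q$, where $OO$ denotes the tangent at $O$. The map $\psi$ is injective, and the rule
$$\operatorname{slp}(PQ)=\psi(P+Q)$$
makes $\mathcal Q$ an abelian group. Up to an affine map, $\mathcal Q$ is one of the following:

- $\{(u,u^2)\}$, with group $\mathbb R$;
- $\{(u,1/u)\}$, with group $\mathbb R^*$;
- $\{(\cos2\pi u,\sin 2\pi u)\}$, with group $\mathbb R/\mathbb Z$.

An equation $2x=f$ thus has at most two solutions. For $W\subseteq\mathcal Q$ we have $\operatorname{slp}(W)=\psi(W\hat+W)$, so $|W+W|\le|\operatorname{slp}(W)|+|W|$.

Let $\theta$ be the homomorphism given by $u$, $\log|u|$ and $u$ in the three cases. As a function of $s=\psi(P)$, it has derivative $c/q(1,s)$, where $c\ne0$ and $q$ is the quadratic part of the equation of $\mathcal Q$. This is immediate in the normal forms, and it is preserved by linear changes of coordinates.

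The *energy* $\mathcal E(V)$ of a finite subset $V$ of a group is the number of solutions of $g_1^{-1}g_2=g_3^{-1}g_4$ in $V$. This equation is equivalent to $g_3g_1^{-1}=g_4g_2^{-1}$. Two applications of the Cauchy–Schwarz inequality therefore give
$$\#\{(g_i)\in V_1\times\dots\times V_4:\ g_1^{-1}g_2=g_3^{-1}g_4\}\le\prod_{i=1}^4\mathcal E(V_i)^{1/4}.\tag{1}$$
In particular, $\mathcal E^{1/4}$ is subadditive under unions.

We use the following known results.

- **(F1)** (Szemerédi–Trotter [20].) Given $L$ lines and $r\ge2$, at most $O(L^2/r^3+L/r)$ points lie on $r$ or more of the lines.
- **(F2)** (Roche-Newton–Warren [17].) Given four pencils of $n$ lines with non-collinear centres, at most $O(n^{11/6})$ points lie on a line of each pencil.
- **(F3)** (Petridis–Roche-Newton–Rudnev–Warren [13].) Identify the map $x\mapsto\lambda x+t$ of $\mathbb R$ with the point $(\lambda,t)$. If a set $V$ of $N$ such maps has at most $M$ points on any line, and at most $M'$ with the same $\lambda$, then $\mathcal E(V)=O(M'^{1/2}N^{5/2}+MN^2)$.
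- **(F4)** (Balog–Szemerédi [1].) For fixed $\ell$, a set of $N$ points of $\mathbb R^2$ with no $\ell$-term arithmetic progression has additive energy $o(N^3)$.
- **(F5)** (Elekes–Nathanson–Ruzsa [5].) If $\phi$ is strictly convex or strictly concave on an interval containing $A$, then $|A+A|\,|\phi(A)+\phi(A)|=\Omega(|A|^{5/2})$.
- **(F6)** (Kővári–Sós–Turán [11].) Suppose a bipartite graph has at most $N$ vertices on each side, and any $b$ vertices of one given side have fewer than $a$ common neighbours. Then it has $O_{a,b}(N^{2-1/b})$ edges.
- **(F7)** (Kneser, see [21].) If $H$ is the stabilizer of $A+B$, then $|A+B|\ge|A+H|+|B+H|-|H|$.
- **(F8)** (Lev [12].) Suppose a finite subset $A$ of an abelian group cannot be covered by fewer than $\nu$ cosets of a finite subgroup, and $|A+A|<3(1-1/\nu)|A|$. Then $A\subseteq P+H$ for an arithmetic progression $P$ and a finite subgroup $H$ with $|P+H|=|P||H|$ and $(|P|-1)|H|\le|A+A|-|A|$.

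## 3 NP-completeness of the restricted SCGD problem

We describe the idea in Section 3.1, prove two lemmas in Section 3.2 and give the reduction in Section 3.3.

### 3.1 Motivation

On a fixed conic, SCGD asks for a large set $A$ with $A\hat+A$ inside a given set $T$. We encode an instance of CLIQUE in a small part of $T$ and pad it with a long progression of $N$ points.

On a parabola, the padding uses $2N$ slopes, and joining it to the small part uses about $N$ more. On a circle, the progression can be a regular polygon, which saves $N$ slopes. The difficulty is to exclude drawings that do not lie on the intended conic. Theorem 1.4 does this up to $O(1)$ points, and a gap in the CLIQUE instance absorbs the loss.

### 3.2 Two lemmas

**Lemma 3.1.** *Let $\mathcal Q_0$ be the parabola $y=x^2$ or the unit circle, with slope map $\psi_0$, and let $T\subseteq \mathcal Q_0$. Let $W$ be a subset of a conic $\mathcal Q$ with $\operatorname{slp}(W)\subseteq\psi_0(T)$ and $|T+T|=O(|W|)$. If $|W|$ is large enough, then $\mathcal Q$ is homothetic to $\mathcal Q_0$.*

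*Proof.* Choose the origin $O$ of $\mathcal Q$ in $W$. Then $\psi(W\setminus\{O\})\subseteq\psi_0(T)$ and $|W+W|=O(|W|)$. Let $q,q_0$ be the quadratic parts of the two equations. If they are proportional, the conics are homothetic.

Otherwise $d\theta/d\theta_0=c\,q_0(1,s)/q(1,s)$ is a non-constant rational function of degree at most two. So the slopes split into $O(1)$ intervals on each of which $\theta$ is a strictly convex or concave function of $\theta_0$. Here we lift values in $\mathbb R/\mathbb Z$ to bounded real intervals, which enlarges sumsets by a bounded factor. One of the intervals contains $\Omega(|W|)$ elements of $\psi(W)$. Now (F5) gives $|W|^{5/2}=O(|W|^2)$, a contradiction. ∎

Let $G$ be a graph. Label its vertices with integers $b_v\in[1,M]$ such that a sum of four labels determines its summands up to order. The greedy algorithm finds such labels in polynomial time, with $M$ polynomial in the size of $G$ (see [15, Section 3.4]). Encoding graphs by such labels is a familiar device; compare [7, 15].

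**Lemma 3.2.** *Let $c,\delta$ be elements of an abelian group, with $\delta$ of order greater than $4M$ (possibly infinite). If $|A|\ge5$ and $A\hat+A\subseteq\{c+(b_u+b_v)\delta: uv\in E(G)\}$, then $G$ has a clique of size $|A|$.*

*Proof.* Write $A=\{x_1,x_2,\dots\}$. Let $\chi_{ij}\in\mathbb R^{V(G)}$ be the indicator vector of the edge corresponding to $x_i+x_j$. By the choice of labels, $\chi_{ij}+\chi_{lp}=\chi_{il}+\chi_{jp}$ for distinct indices. Hence $y_i=\frac12(\chi_{ij}+\chi_{il}-\chi_{jl})$ does not depend on $j$ and $l$. We have $y_i+y_j=\chi_{ij}$, and the coordinates of $y_i$ sum to $1$.

Fix a vertex $v$. The numbers $y_i(v)$ have pairwise sums in $\{0,1\}$, so all of them but at most one are equal. Either the common value is $0$ and the possible exception is $1$, or the common value is $\frac12$ and the possible exception is $-\frac12$.

The number of vertices of the second kind is even, because each $y_i$ has coordinate sum $1$. If $u,v$ were two of them, there would be three indices $i,j,l$ that are exceptional for neither. Then $\chi_{ij}=\chi_{il}$, so $x_j=x_l$, which is false.

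Thus every $y_i$ is the indicator vector of a single vertex, and these vertices form a clique. ∎

### 3.3 Proof of NP-completeness

*Proof of Theorems 1.2(a) and 1.3(a).* Membership in NP for integer slopes is proved in [15]. We may assume $\varepsilon\le1$. Let $C'$ be the constant of Theorem 1.4 for $C=4$ and $m=2$, and fix an integer $w>C'+10$.

Take an instance $(G_0,\kappa)$ of CLIQUE. Form $G$ by replacing each vertex with a clique of size $w$ and each edge with a complete bipartite graph. The clique number $\operatorname{cl}(G)$ is then either at least $w\kappa$ or at most $w(\kappa-1)$, according to the answer.

Label $G$ as above, with $M$ larger than a suitable constant. Put $N=(5M)^{\lceil1/\varepsilon\rceil}$ and $k=N+w\kappa$, and define:

| $\mathcal Q_0$ | group | $\delta$ | $D$ | $T_0$ | $T_1$ |
|---|---|---|---|---|---|
| parabola | $\mathbb R$ | $1$ | $100N$ | $\{0,\dots,2N\}$ | $D+\{0,\dots,N+M\}$ |
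| circle | $\mathbb R/\mathbb Z$ | $1/N$ | $1/(7N)$ | $\langle\delta\rangle$ | $D+\langle\delta\rangle$ |

In both cases let
$$T_2=\{2D+(b_u+b_v)\delta:uv\in E(G)\},\qquad T=T_0\cup T_1\cup T_2,\qquad S=\psi_0(T).$$
On the parabola, $\psi_0(u)=u$ and $n\le3N+3M+2\le3k+k^\varepsilon$. On the circle, $\psi_0(u)=\tan(\pi u+\pi/2)$ and $n\le 2N+2M\le2k+k^\varepsilon$. The construction takes polynomial time.

If $G$ has a clique $X$ of size $w\kappa$, then $\{\delta,2\delta,\dots,N\delta\}\cup\{D+b_v\delta:v\in X\}$ is a solution.

Conversely, let $K$ be a solution. By Theorem 1.4, at least $k-C'$ of its points lie on a conic. Since $|T+T|=O(N)$, Lemma 3.1 shows that this conic is homothetic to $\mathcal Q_0$. We obtain a set $A\subseteq\mathcal Q_0$ with $|A|\ge k-C'$ and $A\hat+A\subseteq T$.

Call two elements of $A$ *close* if they differ by at most $2N$ (parabola) or by an element of $\langle\delta\rangle$ (circle). Any difference $x-x'$ equals $(x+y)-(x'+y)\in T-T$ for a third element $y$. On the parabola, elements that are not close therefore differ by at least $98N$. So closeness is an equivalence relation in both cases.

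There are at most four classes. Indeed, for fixed $y$ and $x\ne y$, the block $T_i$ containing $x+y$ determines the class of $x$.

If a class has at least two elements, its restricted sums lie in a single $T_i$, and we call $i$ its *type*. We claim that two distinct classes of types $i,j$ must have $\{i,j\}=\{0,2\}$. Take $x$ in the first class and $y$ in the second.

- On the parabola, $x$ and $y$ are within $2N$ of $iD/2$ and $jD/2$. So $i\neq j$, and $x+y\in T$ forces $i+j$ to be even.
- On the circle, work modulo $\langle\delta\rangle$, where $D$ has order $7$. We have $2x\equiv iD$, $2y\equiv jD$ and $x-y\in\langle D\rangle$, so $i\ne j$. Also $x+y\equiv lD$ with $l\in\{0,1,2\}$. Hence $i+j\equiv 2l\pmod 7$, and $i+j$ is even.

A class of type $0$ or $1$ has at most $N+2$ elements. On the parabola, this follows from the bound $|B\hat+B|\ge2|B|-3$ for sets of reals. A class of type $2$ has at most $\max(\operatorname{cl}(G),4)$ elements, by Lemma 3.2. Therefore
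$$N+w\kappa-C'\le|A|\le N+6+\max(\operatorname{cl}(G),4).$$
It follows that $\operatorname{cl}(G)>w(\kappa-1)$, so $G_0$ has a clique of size $\kappa$. ∎

## 4 Point sets with few slopes

In this section we prove Theorem 1.4. Let $K$ be as in that theorem, and put $S=\operatorname{slp}(K)=\{s_1<\dots<s_n\}$. We may assume that no slope is vertical. We may also assume that $k$ is large, by enlarging $C'$. Implied constants depend on $C$ and $m$, and we have $n=\Theta(k)$.

### 4.1 Motivation

A drawing of $K_{3,3}$ that does not lie on a conic is determined, up to homothety, by its nine slopes. If these slopes are close together in $S$, there are only slightly more than $k$ ways to choose them. So, unless such local drawings usually lie on conics, $K$ contains many homothetic copies of the same small configurations.

We rule this out in Sections 4.2 and 4.3. In Section 4.4 we merge the resulting small conics into a large one, and in Section 4.5 we bound the number of points outside it. The use of locally dense subconfigurations follows Solymosi [18].

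### 4.2 Homothetic copies

For a simple list $\tau$ of at least three points of $K$, define
$$V(\tau)=\{g\in\mathbb H:g\tau\subseteq K\},\qquad N(\tau)=|V(\tau)|.$$
Thus $N(\tau)$ is the number of lists in $K$ homothetic to $\tau$.

Let $\Lambda(\tau)$ be the set of points of the plane that lie, for each $P\in\tau$, on a line through $P$ with slope in $S$. Since homotheties preserve slopes,
$$g^{-1}K\subseteq\Lambda(\tau)\qquad\text{for all }g\in V(\tau).\tag{2}$$
Note that $K$ has $(1-o(1))k^4$ simple quadruples.

**Lemma 4.1.** *The sum of $|\Lambda(\tau)|$ is $O(k^4\log k)$ over simple triples and $O(k^5)$ over simple quadruples. Moreover, $|\Lambda(\tau)|=O(k^{11/6})$ for every simple quadruple.*

*Proof.* Consider the at most $kn$ lines that meet $K$ and have slope in $S$. Let $\nu(\xi)\le n$ be the number of them through a point $\xi$.

If $\xi\in\Lambda(\tau)$, then each point of $\tau$ is on one of these $\nu(\xi)$ lines. So $\nu(\xi)\ge2$, and $\xi$ is counted by at most $(m\nu(\xi))^j$ lists of length $j$. By (F1), there are $O(k^4/r^3)$ points with $\nu(\xi)\ge r$, for $2\le r\le n$. Summing over dyadic $r$ gives the first two bounds. The last one is (F2). ∎

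**Lemma 4.2.** *We have $\mathcal E(V(\tau))=o(N(\tau)^3)$ as $N(\tau)\to\infty$, uniformly in $K$ and $\tau$.*

*Proof.* Write $V=V(\tau)$ and $N=|V|$, and view $V$ as a set of points $(\lambda,t)\in\mathbb R^3$. Along a line of $\mathbb R^3$, the map $g\mapsto g(P)$ is affine, and it is non-constant for some $P\in\tau$. Since $g(P)\in K$ for $g\in V$, the line contains at most $m$ points of $V$.

Fix $\eta>0$ and partition $V$ according to the ratio $\lambda$. At most $1/\eta$ parts have more than $\eta N$ elements. The energy of such a part is the additive energy of a planar set with at most $m$ collinear points. It is $o(N^3)$ by (F4).

Let $V'$ be the union of the other parts. For a generic linear form $\pi$, the homomorphism $(\lambda,t)\mapsto(\lambda,\pi(t))$ is injective on $V'$. It also preserves the non-collinearity of triples in $V'$ with distinct ratios. So (F3) applies to the image with $M=\max(\eta N,m)$ and $M'=\eta N$. It gives $\mathcal E(V')=O(\eta^{1/2}N^3)$ for large $N$.

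We conclude by the subadditivity of $\mathcal E^{1/4}$, since $\eta$ is arbitrary. ∎

The next proof uses an entropy variant of the Katz–Koester trick [10]. We write $\operatorname{Ent}$ for Shannon entropy.

**Proposition 4.3.** *All but $o(k^4)$ simple quadruples $\tau$ in $K$ satisfy $N(\tau)\le\log k$.*

*Proof.* Let $\tau,\tau'$ be independent, uniformly random simple quadruples in $K$. Given these, choose $g\in V(\tau)$ and $g'\in V(\tau')$ uniformly and independently. Let $\phi(\tau,\tau')$ be the entropy of $g^{-1}g'$. Write $N=N(\tau)$ and $N'=N(\tau')$.

Fix $\tau$ for the moment. The quadruples $\tau'$ and $g^{-1}\tau'$ have the same homothety class $[\tau']$. Given this class, $\tau'$ is the image of a fixed representative $\tau'_0$ under a uniform element of $V(\tau'_0)$. Therefore
$$\operatorname{Ent}(\tau')=\operatorname{Ent}([\tau'])+\mathbb E_{\tau'}\log N',\qquad \operatorname{Ent}(g^{-1}\tau')=\operatorname{Ent}([\tau'])+\mathbb E_{\tau'}\phi(\tau,\tau').$$
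The first entropy is $4\log k-o(1)$. By (2), the second is at most $4\log|\Lambda(\tau)|$.

Subtract the two identities and average over $\tau$. By Jensen's inequality and Lemma 4.1,
$$\mathbb E[\phi-\log N']\le4\log\big(\mathbb E|\Lambda(\tau)|/k\big)+o(1)=O(1).$$
As $N$ and $N'$ have the same distribution, the variable $\Delta=2\phi-\log N-\log N'$ has expectation $O(1)$.

Now fix both $\tau$ and $\tau'$. Two independent copies of $g^{-1}g'$ coincide with probability at least $e^{-\phi}$. Using (1) and the trivial bound $\mathcal E(V(\tau'))\le N'^3$, we get
$$N^2N'^2e^{-\phi}\le\big(\mathcal E(V(\tau))\,N'^3\big)^{1/2}.$$
This says that $\mathcal E(V(\tau))\ge e^{-\Delta}N^3$. In particular, $\Delta\ge0$. By Lemma 4.2, $N>\log k$ forces $\Delta$ to exceed a quantity that tends to infinity with $k$. Markov's inequality finishes the proof. ∎

### 4.3 Local conics

The following lemma is a form of the theorem of Bolker and Roth on bipartite frameworks [3]. We include a short proof.

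**Lemma 4.4.** *Let $(P_1,P_2,P_3,Q_1,Q_2,Q_3)$ be a simple list that does not lie on a conic. Any simple list $(P'_1,\dots,Q'_3)$ with $P_i'Q_j'\parallel P_iQ_j$ for all $i,j$ is homothetic to it.*

*Proof.* Let $\alpha,\beta$ be the affine maps with $\alpha(P_i)=P_i'$ and $\beta(Q_j)=Q_j'$. Put
$$F(x,y)=\det\big(x-y,\ \alpha(x)-\beta(y)\big).$$
We can write $F(x,y)=f_1(x)+f_2(y)+B(x,y)$, where $B$ is affine in each variable and $f_1,f_2$ have degree at most two. By moving affine functions into $B$, we arrange that $f_1(P_i)=f_2(Q_j)=0$ for all $i,j$.

Then $B$ vanishes at all nine pairs $(P_i,Q_j)$, so $B=0$. Since $F(x,x)=0$, we get $f_2=-f_1$. Thus $f_1$ vanishes at all six points, and so $f_1=0$.

Hence $F=0$. Expanding $F(x,x-td)$ in powers of $t$ shows that $\alpha=\beta$, and that their linear part maps every vector $d$ to a multiple of $d$. ∎

Put $R=\lceil k^{1/1000}\rceil$ and $D_j=2^jR$ for $0\le j\le J$, where $J$ is minimal with $D_J\ge n$. The *windows of level $j$* are the sets $\{s_i:(a-1)D_j<i\le aD_j\}$, for $a=1,2,\dots$

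A simple list $(P_1,P_2,P_3,Q_1,Q_2,Q_3)$ in $K$ is *local* if the nine chords $P_iQ_j$ have their slopes in one window of level $0$. A chord is *bad* if it is one of the nine chords of a local list that does not lie on a conic. Otherwise it is *good*.

**Proposition 4.5.** *There are $o(k^2)$ bad chords.*

*Proof.* Each bad chord $PQ$ extends to $(1-o(1))k^2$ simple quadruples $(P,Q,X,Y)$. So it suffices to show that there are $o(k^4)$ such quadruples in total. By Lemma 4.1 and Proposition 4.3, all but $o(k^4)$ of them satisfy
$$|\Lambda(P,Q,X)|\le k\log^2k\qquad\text{and}\qquad N(P,Q,X,Y)\le\log k.$$
We count these by homothety classes.

By Lemma 4.4, the local lists that do not lie on a conic fall into $O(kR^8)$ classes. We may suppose that $(P,Q)=(P_1,Q_1)$ in such a list. When the list is mapped to a fixed representative of its class, (2) and Lemma 4.1 leave $O(k^{11/6})$ positions for the image of $X$. So the triples $(P,Q,X)$ fall into $O(k^{17/6}R^8)$ classes.

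By (2) again, each of these gives at most $k\log^2k$ classes of quadruples. Each class of quadruples has at most $\log k$ members. The total is $O(k^{23/6}R^8\log^3k)=o(k^4)$. ∎

### 4.4 Construction of a large conic

We use the rotating order of Goodman and Pollack [8]. Let $\rho_i(P)$ be the rank of $P=(x,y)$ when $K$ is sorted by $y-sx$, for $s$ slightly larger than $s_i$.

Passing the slope $s_i$ reverses disjoint blocks of at most $m$ consecutive points. So each rank changes by at most $m$, and the endpoints of a chord of slope $s_i$ have ranks differing by at most $m$. Consequently, if $\omega$ is a window of level $j$, then
$$|\rho_i(P)-\rho_i(Q)|\le2mD_j\qquad\text{whenever }s_i\in\omega\text{ and }\operatorname{slp}(PQ)\in\omega.\tag{3}$$

Let $B_\omega(P)$ be the set of points that can be reached from $P$ by at most two chords with slopes in $\omega$. By (3), for every $s_i\in\omega$, the $\rho_i$-ranks of this set lie in an interval of length $O(D_j)$.

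**Lemma 4.6.** *Let $Y,Y'\subseteq K$ be disjoint, with $|Y|=m+1$ and $|Y'|>10m$. Suppose that all chords between $Y$ and $Y'$ are good and have slopes in one window of level $0$. Then some conic contains a point of $Y$ and all but at most $10m$ points of $Y'$.*

*Proof.* Choose non-collinear $P_1,P_2,P_3\in Y$. Then choose $Q_1,Q_2\in Y'$ so that the five points form a simple set. Every $Q_3\in Y'$ outside the ten lines that they span completes them to a local list. Since $P_1Q_1$ is good, $Q_3$ lies on the conic through the five points. ∎

Say that a chord *leaves* a conic if exactly one of its endpoints is on the conic.

**Lemma 4.7.** *Let $\mathcal Q$ be a conic, $\omega$ a window of level $j$, and $P\in K$. The number of good chords that have slope in $\omega$, have both endpoints in $B_\omega(P)$, and leave $\mathcal Q$ is $O(D_j^2R^{-1/(m+1)})$.*

*Proof.* The window $\omega$ consists of at most $D_j/R$ windows of level $0$. Fix one of them, $\omega'$, and a slope $s_i\in\omega'$. By (3), we can cover the $\rho_i$-ranks of $B_\omega(P)$ by $O(D_j/R)$ intervals of length $4mR$, so that every relevant chord with slope in $\omega'$ has both endpoints in one interval.

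In each interval, these chords form a bipartite graph between points on $\mathcal Q$ and points off $\mathcal Q$. No $m+1$ points off $\mathcal Q$ can have $10m+5$ common neighbours. Indeed, the conic given by Lemma 4.6 would then share five points with $\mathcal Q$ and yet differ from it.

By (F6), each such graph has $O(R^{2-1/(m+1)})$ edges. There are $O(D_j^2/R^2)$ graphs. ∎

**Proposition 4.8.** *Some conic contains at least $n/(\log k)^{2m+6}$ points of $K$.*

*Proof.* Put $\gamma=(\log k)^{-2}$ and start with the graph of good chords. As long as some vertex has at least one but fewer than $\gamma D_j$ edges with slope in some window of level $j$, delete those edges.

Each pair consisting of a vertex and a window is used at most once. So at most $(J+1)k\gamma D_J=o(k^2)$ edges are deleted. By Proposition 4.5, the remaining graph is not empty. Edges and neighbours now refer to this graph, and an *$\omega$-neighbour* is a neighbour along an edge with slope in $\omega$.

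Choose an edge, and let $\omega_0\subseteq\dots\subseteq\omega_J$ be the windows containing its slope. We construct a conic $\mathcal Q$ and points $P_0,\dots,P_J$ such that
$$P_j\text{ has at least }\gamma^{m+3}D_j\ \ \omega_j\text{-neighbours on }\mathcal Q.\tag{4}$$
The case $j=J$ gives the proposition.

Let $P_0$ be an endpoint of the chosen edge. It has at least $\gamma R$ $\omega_0$-neighbours. Each of these has at least $\gamma R$ $\omega_0$-neighbours in $B_{\omega_0}(P_0)$, a set of size $O(R)$. By double counting, some $m+1$ points of that set have $\Omega(\gamma^{m+2}R)$ common $\omega_0$-neighbours among those of $P_0$. Lemma 4.6 now provides a conic $\mathcal Q$ satisfying (4) for $j=0$.

Assume (4) for some $j<J$. Each of the neighbours in (4) has an edge with slope in $\omega_{j+1}$, and hence has at least $\gamma D_{j+1}$ such edges. All these edges lie within $B_{\omega_{j+1}}(P_j)$.

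Suppose that, for each of these neighbours, at least half of its edges left $\mathcal Q$. We would obtain $\gamma^{m+4}D_j^2$ distinct leaving chords. This contradicts Lemma 4.7, because $R$ is a power of $k$. So one of the neighbours has at least $\gamma D_{j+1}/2$ $\omega_{j+1}$-neighbours on $\mathcal Q$, and we take it as $P_{j+1}$. ∎

### 4.5 The points outside the conic

**Lemma 4.9.** *Let $W$ be a subset of a conic $\mathcal Q$, of size larger than a suitable absolute constant. Let $Z$ be disjoint from $\mathcal Q$, with $\operatorname{slp}(W\cup Z)\subseteq S$. Then $|Z|=O((n/|W|)^6)$.*

*Proof.* Let $\Sigma=\psi(W+W)$. As $|W|\le n+1$, we have $|\Sigma|=O(n)$.

Fix $X\in Z$ and $b\in W$. Both $\psi(w+b)$ and $\operatorname{slp}(Xw)$ are non-constant rational functions of $\psi(w)$, of bounded degree. Order $W$ by $\psi$. After discarding $O(1)$ points, it splits into $O(1)$ runs on which both functions are strictly monotone. Cut the runs into disjoint triples of consecutive points.

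Each run passes through $\Sigma$ and through $S$ at most once. So, for some $L=O(n/|W|)$, at least $|W|/4$ of the triples $(w_1,w_2,w_3)$ have both of the following properties:

- the values $\psi(w_i+b)$ lie among $L$ consecutive elements of $\Sigma$;
- the values $\operatorname{slp}(Xw_i)$ lie among $L$ consecutive elements of $S$.

For each such triple, make a record of the points $a_i=w_i+b$ and the three distinct slopes $\operatorname{slp}(Xw_i)$. There are $O(n^2L^4)$ possible records. A record, together with $b$, determines the triple and $X$.

We claim that each record arises from at most two values of $b$. This gives $|Z||W|^2=O(n^2L^4)$, which is the lemma.

To prove the claim, make a complex affine change of coordinates taking $\mathcal Q$ to $\{(u,u^2)\}$ or $\{(u,1/u)\}$, and identify points with their parameters. Let $t_1,t_2,t_3$ be the recorded slopes in these coordinates. We may assume that they are finite, by discarding two more points of $W$ for each $X$. Lines of slopes $t_i$ through points $(x_i,y_i)$ are concurrent if and only if $y_i-t_ix_i$ is an affine function of $t_i$.

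- *Parabola.* The points have parameters $a_i-b$. The condition is that $(a_i^2-t_ia_i)-2ba_i$ be affine in $t_i$. If this holds for two values of $b$, then both $a_i$ and $a_i^2-t_ia_i$ are affine in $t_i$. Write $a_i=\alpha t_i+\beta$, where $\alpha\ne0$. Then $\alpha(\alpha-1)=0$, so $t_i=(a_i-b)+(b-\beta)$. All three lines therefore pass through the point of parameter $b-\beta$.
- *Hyperbola.* The points have parameters $a_i/b$. The condition is that $b/a_i-t_ia_i/b$ be affine in $t_i$. If this holds for three values of $b$, then both $1/a_i$ and $t_ia_i$ are affine in $t_i$. The product of these two affine functions equals $t$ at three points, hence everywhere. The first function is not constant, so $1/a_i=\alpha t_i$. The chord joining $u$ and $u'$ has slope $-1/(uu')$, so all three lines pass through the point of parameter $-\alpha b$.

In both cases $X\in\mathcal Q$, a contradiction. ∎

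*Proof of Theorem 1.4.* Take the conic $\mathcal Q$ of Proposition 4.8, and put $W=K\cap\mathcal Q$ and $Z=K\setminus\mathcal Q$. Lemma 4.9 gives $|Z|\le(\log k)^{O(1)}$. Hence $|W|\ge k/2$, and a second application of the lemma gives $|Z|=O(1)$. ∎

## 5 Algorithms for the restricted SCGD problem

We treat rational slopes in Section 5.2 and real slopes in Section 5.3. Throughout, $C'$ is the constant of Theorem 1.4 for $C=3$ and $m=2$. Implied constants may depend on $\varepsilon$.

### 5.1 Model of computation and preliminaries

For rational slopes we count bit operations. For real slopes we use the real RAM, as in [15]. A linear change of coordinates lets us assume that no slope is vertical.

By applying an element of $\mathbb H$, we can move any two chosen points of a solution to $(0,0)$ and $(1,s)$, for some $s\in S$. Every other point of the solution is then the intersection of two lines with slopes in $S$, one through each of these points. So the solution lies in a set $\mathcal X$ of $O(n^3)$ points that can be computed from $S$.

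Exhaustive search in $\mathcal X$ handles bounded $k$, and the answer is NO if $n<k-1$. We may therefore assume that $k$ is large and $n\ge k-1$.

**Lemma 5.1.** *If $W$ lies on a conic and $|\operatorname{slp}(W)|\le3|W|$, then $2w\in W\hat+W$ for all but $o(|W|)$ elements $w\in W$.*

*Proof.* Let $E$ be the set of exceptions. Apply $\theta$ to it, keeping only the larger branch in the case of a hyperbola, and lifting to $[0,1)$ in the case of an ellipse. We get a set $E'$ of at least $|E|/2$ reals, with no three-term progression and with $|E'+E'|=O(|W|)$. Its energy is at least $|E'|^4/|E'+E'|$, so (F4) gives $|E'|=o(|W|)$. ∎

### 5.2 Rational slopes

Fix a conic, and call two of its points *in conflict* if the slope between them is not in $S$. We consider sets of the form
$$V=\{0,d,\dots,\ell d\}+H,\tag{5}$$
where $d$ has infinite order and $H$ is a finite subgroup. The *level* of an element of $jd+H$ is $j$.

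The next lemma adapts to our setting the known fact that a very small sumset contains a long progression (see [2]).

**Lemma 5.2.** *Let the slopes be rational, let $n\le(3-\varepsilon)k$, and let $K\subseteq\mathcal X$ be a solution. Then there are a conic $\mathcal Q$, an origin in $W=K\cap\mathcal Q$, and a set $V\supseteq W$ of the form (5) such that:*

1. *$|W|\ge k-C'$, $\ell\le 3k$, $H$ is cyclic of order at most $6$, and $\{d\}\cup H\subseteq W-W$;*
2. *there are a conflict-free union $I$ of consecutive levels of $V$, and a set $\mathcal M$ of disjoint conflicting pairs in $V$, with $|V|-|\mathcal M|\le|I|+8$.*

*Proof.* Take $\mathcal Q$ from Theorem 1.4, and put $w=|W|$ and $T=\psi^{-1}(S)$. The conic is defined over $\mathbb Q$. Its group of rational points embeds in the additive or multiplicative group of a field of degree at most two. So the finite subgroups of this group are cyclic of order at most $6$.

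By Lemma 5.1, $|W+W|\le(3-\varepsilon/2)w$. Apply (F8) with $\nu=w/6$, and move the origin to a point of $W$ of lowest level. We obtain $V\supseteq W$ of the form (5), with
$$\ell h\le(2-\varepsilon/2)w,\qquad\text{where }h=|H|.$$
We may assume that $W$ contains a point $\delta$ of level $\ell$.

The set $W$ has density above $\frac12$ in $V$, by a fixed margin. So it meets two consecutive levels, and it fills more than half of some level. After changing $d$ modulo $H$, we get statement 1.

Call $x\in V$ *left* if $x\notin T$, and *right* if $x+\delta\notin T$.

- If $x$ is left and has level $e$, the involution $y\mapsto x-y$ acts on the levels $0,\dots,e$ with at most two fixed points. It gives at least $(e+1)h/2-1$ disjoint conflicting pairs in these levels.
- If $x$ is right and has level $c$, the involution $y\mapsto x+\delta-y$ likewise gives at least $(\ell-c+1)h/2-1$ disjoint conflicting pairs in the levels $c,\dots,\ell$.

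We claim that every left point has smaller level than every right point. Suppose instead that there are a right point of level $c$ and a left point of level $e\ge c$.

Let $\mu=|V\setminus W|$, and let $\mu'\le(e-c+1)h$ count the points of $V\setminus W$ in the levels $c,\dots,e$. Each conflicting pair contains a point outside $W$, so
$$\mu+\mu'\ge\tfrac12(\ell+1)h+\tfrac12(e-c+1)h-2\ge\tfrac12(w+\mu)+\tfrac12\mu'-2.$$
That is, $\mu+\mu'\ge w-4$. Since $\mu\le(1-\varepsilon/2)w+h$, the case $c=e$ is impossible. In particular, no point is both left and right.

Now choose $c$ and $e$ with $e-c$ minimal, so that no point of an intermediate level is left or right. Consider the distinct elements $x$ and $x+\delta$, for $x\in V$ of level less than $\ell$. At least one of the two is in $T$. Both are in $T$ if $x\in W\setminus\{0\}$, or if the level of $x$ is strictly between $c$ and $e$. Hence
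$$n\ge(w+\mu)+w+\mu'-O(1)\ge3w-O(1).$$
This contradiction proves the claim.

Finally, let $e$ be the largest level of a left point, or $-1$ if there is none. Let $c$ be the smallest level of a right point, or $\ell+1$ if there is none. By the claim, the two families of conflicting pairs above are disjoint. Their union $\mathcal M$ satisfies
$$|V|-|\mathcal M|\le(\ell+c-e)h/2+2.$$
Every element of $\mathbb Zd+H$ with level strictly between $e$ and $\ell+c$ belongs to $T$. So the union $I$ of the levels $j$ with $e<2j<\ell+c$ is conflict-free. It has at least $(\ell+c-e)h/2-6$ points. ∎

*Proof of Theorem 1.2(b).* The algorithm runs through all conics containing five points of $\mathcal X$ and all origins in $\mathcal X$ on them. For each, it runs through all sets $V$ of the form (5) with $\ell\le3k$ and $|H|\le6$, where $d$ and a generator of $H$ are differences of points of $\mathcal X$ on the conic. There are polynomially many choices, each of polynomial bit size. For each choice it does the following.

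**1:** If some union of consecutive levels of $V$ is conflict-free and has at least $k$ points, return YES.

**2:** Compute a maximum set $\mathcal M$ of disjoint conflicting pairs in $V$. If $|V|-|\mathcal M|>k+8$, go to the next choice.

**3:** For every set $Z$ of at most $C'$ points of $\mathcal X$ off the conic, decide whether $k-|Z|$ points of $V$ complete $Z$ to a solution. If they do, return YES.

If no choice succeeds, it returns NO. A positive answer is always correct. If a solution exists, consider the set $V$ of Lemma 5.2. Either step 1 succeeds, or $|I|<k$, in which case step 3 is reached and succeeds.

It remains to perform step 3 in polynomial time. The pairs of $\mathcal M$ and the unmatched points partition $V$ into at most $k+8$ parts. A solution uses at most one point from each part, so it omits at most $C'+8$ parts. Try all possibilities for the omitted parts.

We must then pick one point from each remaining part. No three points of a conic are collinear. So, once $Z$ itself has been checked, every constraint on slopes or collinearity involves at most two of the picked points. This is an instance of 2-SAT. ∎

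### 5.3 Real slopes

*Proof of Theorem 1.5.* (a) Take the conic $\mathcal Q$ of Theorem 1.4, and choose the origin in $W=K\cap\mathcal Q$. Let $W'=\{w\in W:2w\in W\hat+W\}$. Then $W'+W=W\hat+W$, and $|W'|=k-o(k)$ by Lemma 5.1.

Let $H$ be the stabilizer of $W'+W$, and put $h=|H|$ and $U=W+H$. By (F7),
$$h-|U\setminus W|\ \ge\ |W|+|W'|-n\ \ge\ \varepsilon k/2.$$
So $H$ is large. Hence $\mathcal Q$ is an ellipse, and the cosets of $H$ are affinely-regular polygons.

Each coset in $U$ contains at least $\varepsilon k/2$ points of $W$, and therefore meets $W'$. It follows that $U+U=W'+W+H=W\hat+W$, so $\operatorname{slp}(U)\subseteq\operatorname{slp}(K)$. If $U$ consists of $r$ cosets, then (F7) gives
$$n\ge|U+U|\ge(2r-1)h.\tag{6}$$
In particular, $r\le4/\varepsilon$.

We may assume that $\mathcal Q$ is the unit circle. Suppose that some $X\in K\setminus\mathcal Q$ is not the centre. Let $\phi(w)$ be the second intersection of the line $Xw$ with the circle. In angular coordinates, $\phi'$ has constant sign and
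$$|\phi'(w)|=\frac{\big|1-|X|^2\big|}{|Xw|^2}.$$
So $\phi$ is strictly convex or concave on each of two half-circles.

If $w\in W$ and $\operatorname{slp}(Xw)\in\psi(U+U)$, then $\phi(w)\in U+U-U$. Thus $w$ and $\phi(w)$ both lie in a union of $O(1)$ cosets of $H$. By (F5), there are $O(k^{4/5})$ such points $w$. The lines $Xw$ have distinct slopes, so
$$n\ge|U+U|+|W|-o(k)\ge2k-o(k),$$
a contradiction.

(b) Apply (a) with $\varepsilon=\frac12$. If $r\ge2$, then (6) gives $n\ge\frac32rh\ge\frac32(k-1)$. So $r=1$ and $U=H$.

Suppose that $K$ contains the centre. If $h$ is even, then $W$ has no antipodal pair, so $n\ge h\ge2(k-1)$. If $h$ is odd, the $k-1$ slopes $\psi(2w+\frac12)$ from the centre to $W$ lie outside $\psi(H)$. Then $n\ge h+k-1\ge2(k-1)$. Both cases are impossible. Hence $K\subseteq U$ and $n=h$.

(c) Let $h\ge3$ be odd, and let $H$ be the subgroup of order $h$ of the unit circle $\mathbb R/\mathbb Z$. Let $K$ consist of $H$, $H+\frac14$ and the centre. No two of these points are antipodal, so $K$ is simple.

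The chords between points of the circle have as slopes the images under $\psi$ of the three cosets $H$, $H+\frac14$ and $H+\frac12$. The line from the centre to $w$ has slope $\psi(2w+\frac12)$, which is already among these. So $k=2h+1$ and $n=3h$, and the centre lies inside the convex hull of $H$. ∎

*Proof of Theorem 1.3(b).* Suppose that a solution $K$ exists, and take $U$ as in the proof of Theorem 1.5(a). Normalize as in Section 5.1, using two points of $K\cap U$. Then $U\subseteq\mathcal X$, since $U$ is simple and has its slopes in $S$.

The set $U$ is determined by five points of its conic, the origin, a generator of $H$, and at most $4/\varepsilon$ coset representatives. All of these are points of $U$. So we can list polynomially many candidates for $U$.

For each candidate, test the set itself and its union with the centre of the ellipse. Return YES if one of the tested sets is simple, has at least $k$ points, and has its slopes in $S$. Otherwise return NO. For the correct candidate, either $|U|\ge k$, or $K$ is exactly $U$ together with the centre. So the algorithm is correct. ∎

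**Remark 5.3.** The two algorithms of [15, Section 4] use Jamison's conjecture only to place a solution inside an affinely-regular polygon with slopes in $S$. By Theorem 1.5(b), they are unconditionally correct for large $k$ when $n<\frac32(k-1)$. In that range, SCGD therefore has a deterministic algorithm running in time $O(n(n-k+1)^4)$ and a Monte-Carlo algorithm running in time $O(n)$, for sorted input.
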